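# Inscribed Ellipsoids for Nondual Convex Optimization: Determinism and Optimal Oracle Rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax error of first-order minimization of a convex function, $G$-Lipschitz in $\ell_q$, over an $\ell_p$-ball of radius $R$ in $\mathbb R^d$. For all $1\le p,q\le\infty$ and $T\le d$ queries it equals, up to universal constants,
$$GR\,\sqrt{\min\{p^*,q^*,\log(ed/T),T\}}\ \ (d/T)^{(1/q-1/p)_+}\ \ T^{-1/p+(1/q-1/2)_+},$$
and it decays as $e^{-\Theta(T/d)}$ afterwards. A deterministic polynomial-time algorithm attains this rate, and the lower bound holds for randomized algorithms. For $p<\min\{q,2\}$, previous algorithms lost logarithmic factors in $d$ and $T$, and the efficient ones were randomized. For example, we obtain the dimension-free rate $O(GR/T)$ for Euclidean-Lipschitz objectives on the $\ell_1$-ball. The algorithm is a penalized method of inscribed ellipsoids whose dimension grows during the run. We also determine the deterministic minimax error of Hölder-smooth objectives for $T\le cd$, again up to universal constants. This removes the logarithmic gaps left in the COLT 2015 open problem of Guzmán.

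## 1 Introduction

Minimizing a Lipschitz convex function from values and subgradients is a basic problem of black-box optimization. The classical theory [NY83] measures the domain and the Lipschitz constant in the same norm. Guzmán [Guz15] asked what happens when the domain is an $\ell_p$-ball and regularity is measured in $\ell_q$. For $p<\min\{q,2\}$, his lower bounds left room for the rate $T^{-\theta}$, where
$$\theta=\frac1p-\Big(\frac1q-\frac12\Big)_+ .$$
This is faster than the $T^{-1/2}$ of mirror descent.

Bullins, Guzmán, Martínez-Rubio and Molina [BGMM26] proved that $\widetilde O(T^{-\theta})$ is attainable, by an exponential-time strategy. Martínez-Rubio and Guzmán [MG26] attained it in randomized polynomial time, through a reduction to chasing nested convex bodies. Loginov et al. [LGD+26] treated $(p,q)=(1,2)$ with Steiner points, with error $O(\sqrt{\log T\log d}/T)$. They asked whether the logarithms are necessary and whether their centers can be computed deterministically in polynomial time.

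We show that neither logarithms nor randomness are needed. Better bounds on total movement cannot give this result. On a simplex with $T+1$ vertices, an adversary who repeatedly forces the largest coordinate to zero makes every selector travel $\Omega(\log T)$; see [LGD+26] for the Steiner point. We therefore count cuts with a different potential.

The potential is the optimal value of a convex program over ellipsoids that satisfy all past cuts. It equals an $\ell_1$-type penalty on the center minus the log-volume. A cut through the center raises this value by a constant, as in the classical method of inscribed ellipsoids. Deep cuts leave room for a ball around the minimizer, and moving a ball there costs only the $\ell_1$-norm of the minimizer. The dimension plays no part in this cost. For $q<2$ there is no room for a full-dimensional ball, so we begin with a zero-dimensional ellipsoid and add coordinates when the potential can pay for them.

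**Contributions.**

1. We give a deterministic polynomial-time algorithm with the optimal rate for all $p,q,d,T$ (Theorem 2.1). In the range of the main theorem of [MG26], its error is $O(\sqrt{q^*}\,GR\,T^{-\theta})$ with a universal constant.
2. We prove matching lower bounds with constants independent of $p$ and $q$. In particular, the rate at $p=q=1$ is $\sqrt{\log(ed/T)/T}$ for $\log(ed)\le T\le d$. This improves the $\sqrt{\log(d)/T}$ of mirror descent when $d=T^{1+o(1)}$.
3. We obtain the optimal deterministic Hölder-smooth rates for all $p,q$ and $T\le cd$ (Theorem 2.2). The lower bound uses a one-sided soft maximum, which avoids the logarithmic cost of smoothing in $\ell_\infty$.

### 1.1 Further related work

**Cutting planes.** The method of inscribed ellipsoids is due to Tarasov, Khachiyan and Erlikh [TKE88]; see also [Kha90] and the volumetric method [Vai96]. Their guarantees require at least $d$ queries. Our analysis starts from the optimality conditions behind John's theorem [Joh48]. Treating large coordinates in $\ell_1$ and small ones with a strongly convex penalty follows the head-tail decomposition of [MG26]. Huber-type penalties appear in [Ouy26, LGD+26].

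**Smooth objectives.** Rates that are optimal up to logarithms were obtained in [MBGM26], and in [LGD+26] for $(1,2)$. Rates without logarithms were known in the nondual regime for quadratics with $q=2$ [Ouy26, LGD+26]. Our reduction adapts accelerated level methods [Lan15] and the accept-or-reject step of [LGD+26].

**Lower bounds.** For fixed $p<\infty$ and $q$, our high-dimensional Lipschitz lower bound is essentially known [MS04, Guz15, MG26]. We rederive it with uniform constants, using an argument from the theory of random sign polytopes [MS90, LPRT05]. The resisting oracle for smooth functions is that of Guzmán and Nemirovski [GN15], whose smoothing loses a logarithm at $q=\infty$.

## 2 Setting and main results

Let $B_p^d$ be the unit $\ell_p$-ball, $p^*$ the conjugate exponent, $\mathcal X=RB_p^d$, and $f^\star=\min_{\mathcal X}f$. The letters $c,C$ and the symbols $\lesssim,\asymp$ refer to universal positive constants, independent of $p$ and $q$. Unsubscripted norms are Euclidean or operator norms. For a matrix $V$, we write $V_i$ for a row, $V_S$ for a set of rows, and $\|V\|_{r,2}=\|(\|V_i\|)_i\|_r$.

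A first-order oracle returns $f(x)$ and a subgradient. An oracle is *local* if its answer at $x$ depends only on the germ of $f$ at $x$. Running times are in the real-arithmetic model, with unit cost for arithmetic, comparisons, powers and logarithms.

For integers $1\le T\le d$, define
$$\Lambda(T)=\min\{p^*,q^*,\log(ed/T),T\},\qquad \mathcal E(T)=\sqrt{\Lambda(T)}\,(d/T)^{(1/q-1/p)_+}\,T^{-\theta}.$$
Then $\mathcal E(1)=\max_{x\in B_p^d}\|x\|_q$ and $\mathcal E(d)=d^{-\theta}$. We often use that changing $T$ by a constant factor changes $\mathcal E(T)$ by at most a constant factor.

**Theorem 2.1 (Lipschitz $\ell_p/\ell_q$ optimization).** Let $1\le p,q\le\infty$, $d,T\ge1$, and $\bar T=\min\{T,d\}$. Consider convex functions $f:\mathbb R^d\to\mathbb R$ that are $G$-Lipschitz in $\ell_q$.

1. A deterministic algorithm, using at most $T$ first-order queries in $\mathcal X$ and $\operatorname{poly}(d,T)$ operations, returns $\widehat x\in\mathcal X$ with
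$$f(\widehat x)-f^\star\le C\,GR\,\mathcal E(\bar T)\,e^{-cT/d}.$$
2. For every local oracle, every randomized algorithm making $T$ queries in $\mathbb R^d$ and returning a point of $\mathcal X$ has worst-case expected error at least $c\,GR\,\mathcal E(\bar T)\,e^{-CT/d}$.

**Theorem 2.2 (Hölder-smooth $\ell_p/\ell_q$ optimization).** Let $1\le p,q\le\infty$ and $1<\nu\le2$. Consider convex functions on $\mathbb R^d$ with $\|\nabla f(x)-\nabla f(y)\|_{q^*}\le L\|x-y\|_q^{\nu-1}$.

1. For $T\le d$, a deterministic algorithm with at most $T$ queries in $\mathcal X$ has error at most $C\,LR^\nu\,\mathcal E(T)^\nu\,T^{1-\nu}$. Its running time is polynomial in $d$ and $\log(2+\|\nabla f(0)\|_{q^*}/(LR^{\nu-1}))$.
2. For $T\le cd$, every deterministic algorithm with $T$ queries to a local oracle has worst-case error at least $c\,LR^\nu\,\mathcal E(T)^\nu\,T^{1-\nu}$.

The table lists some of the resulting optimal rates, for $G=L=R=1$ and $T\le cd$.

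| Geometry | Lipschitz | Smooth ($\nu=2$) |
|---|---|---|
| $p=1$, $q\ge2$ | $1/T$ | $1/T^3$ |
| fixed $p<\min\{q,2\}$ | $T^{-\theta}$ | $T^{-1-2\theta}$ |
| $p=q=1$, $T\ge\log(ed)$ | $\sqrt{\log(ed/T)/T}$ | $\log(ed/T)/T^2$ |
| $p=q=\infty$ | $1$ | $1/T$ |

## 3 The modular cutting game

In round $t$, a player proposes $z_t\in\mathcal X$ and receives a reply $g_t$ with $\|g_t\|_{q^*}\le1$. A point $x\in\mathcal X$ *survives at depth $\gamma>0$* if
$$\langle g_t,z_t-x\rangle\ge\gamma\quad\text{in every round played.}$$
A strategy *wins at depth $\gamma$ in $N$ rounds* if, whatever the replies, it stops after at most $N$ rounds with no survivor. A zero reply leaves no survivor, so we assume that replies are nonzero.

**Theorem 3.1 (Optimal cutting strategies).** For all $p,q,d,N$, a deterministic strategy running in time $\operatorname{poly}(d,N)$ wins in $N$ rounds at depth $CR\,\mathcal E(\min\{N,d\})\,e^{-cN/d}$.

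Both upper bounds of Section 2 follow from this theorem and the next proposition, proved in Appendix A.

**Proposition 3.2 (Cutting-to-optimization reduction).**

1. A strategy winning at depth $\gamma$ in $N$ rounds yields error at most $G\gamma$ with $N$ queries for Lipschitz objectives.
2. Strategies winning at depth $\gamma_N=CR\,\mathcal E(N)$ in $N$ rounds, for all $N\le d$, yield error $O(L\gamma_T^\nu T^{1-\nu})$ with $T\le d$ queries for Hölder-smooth objectives.

## 4 Warm-up: inscribed ellipsoids in the $\ell_1$-ball

We double the coordinates to make comparators nonnegative. Put $n=2d$ and $\pi m=(m_i-m_{d+i})_{i\le d}$ for $m\in\mathbb R^n$. A point $x$ lifts to $\tilde x=(x_+,x_-)\ge0$, with $\pi\tilde x=x$ and the same $\ell_p$-norm. A reply $g_j$ lifts to $a_j=(g_j,-g_j)$, so that $\langle a_j,m\rangle=\langle g_j,\pi m\rangle$.

Suppose that $\|x\|_1\le K$ on $\mathcal X$ and that $\|g_j\|_2\le\Gamma$ for all replies. After $t$ rounds, consider the following program over centers $m$ and invertible matrices $V\in\mathbb R^{n\times n}$:
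$$\begin{aligned}\text{minimize}\quad&\Phi(m,V)=\sum_i m_i-\log|\det V|\\ \text{subject to}\quad&\pi m\in\mathcal X,\qquad \|V_i\|\le m_i+1\quad(i\le n),\\ &\langle a_j,m\rangle+\|V^\top a_j\|\le\langle g_j,z_j\rangle\quad(j\le t).\end{aligned}\tag{1}$$
The constraints place the ellipsoid $m+VB_2^n$ in a shifted orthant and on the correct side of every cut. The program is invariant under right multiplication of $V$ by orthogonal matrices, and it is convex for symmetric positive definite $V$. Hadamard's inequality gives
$$\Phi\ge\sum_i\big(m_i-\log(1+m_i)\big)\ge0.$$
In particular, sublevel sets are compact.

We call a feasible point *$\delta$-optimal* if its value is within $\delta$ of the minimum. *Strict feasibility* refers to all constraints except $\pi m\in\mathcal X$.

**Lemma 4.1 (Stability).** Let (1) be strictly feasible, with minimizer $(m,V)$. Let $(m',V')$ be $\delta$-optimal, with $\delta\le1$. Put $\omega(V,a)=\|V^\top a\|$. Then for every $a$,
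$$|\langle a,m'-m\rangle|+|\omega(V',a)-\omega(V,a)|\le C\sqrt\delta\,\omega(V,a).\tag{2}$$

*Proof.* By polar decomposition, we may rotate $V'$ so that $V'=VQ$ with $Q$ symmetric positive definite. The program is convex in $(m',Q)$.

Write the cuts and the orthant constraints in the common form $\langle a_j,m\rangle+\omega(V,a_j)\le b_j$, with Lagrange multipliers $\mu_j\ge0$. Set
$$\omega_j=\omega(V,a_j),\qquad u_j=V^\top a_j/\omega_j,\qquad w_j=\mu_j\omega_j.$$
Stationarity in $Q$ reads $\sum_jw_ju_ju_j^\top=I$.

Let $\xi=V^{-1}(m'-m)$ and $\beta_j=\langle u_j,(Q-I)u_j\rangle$. If $w_j>0$, constraint $j$ is tight at $(m,V)$. Its linearization is then nonpositive at $(m',V')$, which means $e_j:=-\langle u_j,\xi\rangle-\beta_j\ge0$. First-order optimality of the Lagrangian gives
$$\operatorname{tr}(Q-I)-\log\det Q+\sum_jw_je_j\le\delta.$$
Hence $\|Q-I\|_F\lesssim\sqrt\delta$. Moreover,
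$$\xi=\sum_jw_j\langle u_j,\xi\rangle u_j=-\sum_jw_j(e_j+\beta_j)u_j,$$
so
$$\|\xi\|\le\delta+\Big(\sum_jw_j\beta_j^2\Big)^{1/2}\le\delta+\|Q-I\|_F\lesssim\sqrt\delta.$$
Now (2) follows from $\langle a,m'-m\rangle=\langle V^\top a,\xi\rangle$ and $V'^\top a=QV^\top a$. ∎

Fix a universal $\delta_0\in(0,1]$ such that $C\sqrt{\delta_0}\le1/4$, for the constant both here and in Lemma 5.4 below. The player proposes $\pi\widehat m$, where $(\widehat m,\widehat V)$ is $\delta_0$-optimal. For any lifted reply $a$ and any $\delta_0$-optimal $(m',V')$, inequality (2) gives
$$\langle a,\widehat m-m'\rangle\le\tfrac12\,\omega(V,a)<\omega(V',a).\tag{3}$$
Thus every $\delta_0$-optimal point violates the new cut, and *each round raises the optimal value by at least $\delta_0$.*

**Proposition 4.2.** For $0<\eta\le1$, this strategy wins at depth $2\eta\Gamma$ in $O(1+K+d\log(1/\eta))$ rounds.

*Proof.* Suppose that $x$ survives. Since $\|a_j\|\le\sqrt2\,\Gamma$, the pair $(\tilde x,\eta I)$ is feasible, and $(\tilde x,\eta I/2)$ is strictly feasible. The first pair has value at most $K+n\log(1/\eta)$. Therefore $t\delta_0\le K+n\log(1/\eta)$. The player stops when $t$ exceeds this bound, or when the solver of Section 6 finds no feasible point. ∎

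For $(p,q)=(1,2)$, rescale to $R=K=N$ and take $\eta=\Gamma=1$. The strategy wins at depth $2R/N$ in $O(N)$ rounds. This already gives the rate $O(GR/T)$ in every dimension.

## 5 Optimal strategies for $\ell_p/\ell_q$ settings

**Theorem 5.1 (Growing ellipsoids).** Let $1\le p\le r\le2$, $\kappa=r-1>0$, and $N\ge\kappa^{-3}$. If replies satisfy $\|g_t\|_{r^*}\le1$, Algorithm 1 wins at depth $2\kappa^{-1/2}R\,N^{1/r-1/p-1/2}$ in $O(N)$ rounds.

Rescale so that $R=N^{1/p}$, and set
$$\gamma=\kappa^{-1/2}N^{1/r-1/2},\qquad \tau=2^9\kappa^{-4},\qquad \lambda=2r(4\tau)^\kappa,\qquad \sigma=\frac1{2\lambda}.$$
The target depth is $2\gamma$. Since $\kappa^{-\kappa}\le e^{1/e}$, we have $2\le\lambda\le16\tau^\kappa\le C$.

Let $h(x)=x^r$ on $[0,4\tau]$, continued affinely with slope $\lambda/2$. For a scalar $y$ and a vector $v$, define the convex $C^1$ penalty
$$\psi(y,v)=h(|y|)+\kappa\,h\Big(\sqrt{y^2+\|v\|^2}\Big).$$
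It satisfies $|\partial_y\psi|\le\lambda$ and $\psi(y,0)\le\lambda|y|^p$.

Let $S\subseteq[n]$ be a set of $k$ *active* coordinates. The ellipsoid is now $k$-dimensional, with $V\in\mathbb R^{n\times k}$ and $V_S$ invertible. Redefine the width as
$$\omega(V,a)=\sqrt{\|V^\top a\|^2+\gamma^2}.$$
The program $P(S,t)$ is
$$\begin{aligned}\text{minimize}\quad&\Phi_S(m,V)=\sum_{i\in S}\frac{m_i}\sigma-\log\Big|\det\frac{V_S}\sigma\Big|+\sum_{i\notin S}\psi(m_i,V_i)\\ \text{subject to}\quad&\pi m\in\mathcal X,\qquad\|V_i\|\le m_i+\sigma\quad(i\in S),\\ &\langle a_j,m\rangle+\omega(V,a_j)\le\langle g_j,z_j\rangle\quad(j\le t).\end{aligned}$$
The empty determinant equals one. As before, the first two terms of $\Phi_S$ have a nonnegative sum, and sublevel sets are compact. Write $\Phi^\star(S,t)$ for the optimal value and $\rho_i=\|(m_i,V_i)\|$ for the length of an inactive row.

**Algorithm 1 (Growing inscribed ellipsoids).** Start with $S=\varnothing$ and $t=0$, and repeat:

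1. Compute a $\delta_0$-optimal point $(\widehat m,\widehat V)$ of $P(S,t)$. Stop if the solver finds no feasible point.
2. If some $i\notin S$ has $\widehat\rho_i>\tau$, add one such $i$ to $S$. Stop if $|S|>\kappa^2N$.
3. If there is no such $i$, propose $z_{t+1}=\pi\widehat m$, receive $g_{t+1}$, and increase $t$. Stop if $t>2\lambda N/\delta_0$.

The analysis uses three lemmas, proved in Appendix B.

**Lemma 5.2 (Budget).** If some point survives at depth $2\gamma$ and $k\le2N$, then $P(S,t)$ is strictly feasible and $0\le\Phi^\star(S,t)\le2\lambda(N+k)$.

**Lemma 5.3 (Activation).** Let $P(S,t)$ be strictly feasible. If a $1$-optimal point has $\widehat\rho_i>\tau$ for some $i\notin S$, then
$$\Phi^\star(S\cup\{i\},t)\ge\Phi^\star(S,t)+7\lambda\kappa^{-2}.$$

**Lemma 5.4 (Stability).** Let $P(S,t)$ be strictly feasible, with $k\le\kappa^2N$ and $\Phi^\star(S,t)\le4\lambda N$. Suppose that a $1$-optimal point has $\widehat\rho_i\le\tau$ for all $i\notin S$. Then (2) holds, with the new $\omega$, for every minimizer $(m,V)$, every $\delta$-optimal $(m',V')$ with $\delta\le1$, and every $a$ with $\|a\|_{r^*}\le\sqrt2$.

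*Proof of Theorem 5.1.* Suppose that a point survives when the algorithm stops. It then survives at all earlier times. Throughout, $k\le\kappa^2N+1\le2N$, so Lemma 5.2 applies and the solver succeeds.

Every activation raises the optimal value by at least $7\lambda\kappa^{-2}$. Whenever step 3 is executed, the hypotheses of Lemma 5.4 hold, and $\|a_{t+1}\|_{r^*}\le2^{1/r^*}\le\sqrt2$. By (3), the value then rises by at least $\delta_0$. Consequently,
$$7\lambda\kappa^{-2}k+\delta_0t\le\Phi^\star(S,t)\le2\lambda(N+k).$$
This gives $k\le\kappa^2N$ and $t\le2\lambda N/\delta_0$. No stopping rule can have applied, a contradiction. ∎

The remaining geometries use a classical regret bound [NY83].

**Fact 5.5 (Mirror descent).** Let $1<s<\infty$, $\mathcal X\subseteq\bar RB_s^d$, and $\|g_t\|_{s^*}\le1$. Lazy mirror descent with regularizer $\|x\|_s^{\max\{s,2\}}$ satisfies, for all $x\in\mathcal X$,
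$$\frac1N\sum_{t\le N}\langle g_t,z_t-x\rangle\le C\sqrt{s^*}\,\bar R\,N^{-1/\max\{s,2\}}.$$
It therefore wins in $N$ rounds at twice this depth.

## 6 Deterministic implementation

We solve each program with the ordinary ellipsoid method [GLS93], taking $V_S$ symmetric positive definite. All constraints have explicit separation oracles, and the objective has an explicit gradient. The method only ever returns feasible points. Accuracy is needed only when a survivor $x$ exists, so assume that one does. Put $\eta=1$ in the setting of Section 5; in Section 4, take $\sigma=1$, $S=[n]$ and $N=\lceil K\rceil$.

Consider the point with center $(1-\zeta)\tilde x$, block $V_S=(\sigma\eta/2)I$, and all other rows zero. For a suitable $\zeta=\eta/\operatorname{poly}(d,N)$, it has slack $\eta/\operatorname{poly}(d,N)$ in every constraint. Thus the feasible set contains a ball $\mathcal B$ of radius $\eta/\operatorname{poly}(d,N)$. On this ball the objective is at most some $H=\operatorname{poly}(d,N,\log(1/\eta))$.

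The sublevel set at height $H$ lies in a known ball of polynomial radius. This follows from Hadamard's inequality for active rows, and from $\psi(m_i,V_i)\ge\kappa(\rho_i-1)$ with $\kappa^{-1}\le N$ for inactive rows.

Shrink $\mathcal B$ towards a minimizer by the factor $\delta_0/H$. All points of the resulting ball are $\delta_0$-optimal. By volume, the ellipsoid method cuts one of them off within $\operatorname{poly}(d,N,\log(1/\eta))$ steps. Only an objective cut at a feasible iterate can do so, and that iterate is then $\delta_0$-optimal. Algorithm 1 solves $O(N)$ programs, so its running time is polynomial.

A proposal in Fact 5.5 minimizes a uniformly convex function over $\mathcal X$. An $\ell_s$-error of $\bar RN^{-1/\max\{s,2\}}$ changes only the constant. The ellipsoid method reaches this accuracy in time polynomial in $d,N,s$ and $\log s^*$. If $s>\max\{2,\log N\}$, proposing $0$ once already attains the stated depth.

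## 7 Optimality in the local oracle model

Both lower bounds embed a cube in the feasible set. The proofs are in Appendix C.

**Lemma 7.1 (Cubes).** There is a universal integer $C_0\ge2$ with the following property. For every integer $1\le M\le\max\{1,d/C_0\}$, some $A\in\mathbb R^{M\times d}$ has all rows in $B_{q^*}^d$ and satisfies $A(B_p^d)\supseteq c\,\mathcal E(M)B_\infty^M$.

For Lipschitz objectives we combine this with the following bound of Braun, Guzmán and Pokutta [BGP17, Theorem VI.5].

**Fact 7.2.** Consider convex functions on $[-1,1]^M$ that are $1$-Lipschitz in $\ell_\infty$, with any local oracle. For $\varepsilon\le c$, a randomized algorithm that finds an $\varepsilon$-minimizer with probability at least $3/4$ needs $cM\log(1/\varepsilon)$ queries in the worst case.

By Markov's inequality, the worst-case expected error after $T$ queries on the cube is at least $ce^{-CT/M}$.

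For smooth objectives, let $\varphi(z)=e^z$ for $z\le0$ and $\varphi(z)=1+z$ for $z\ge0$. Define functions on $\mathbb R^M$ by
$$H_M(y)=y_M-2M+1,\qquad H_t(y)=H_{t+1}(y)+\varphi\big(y_t-2t-H_{t+1}(y)\big).$$

**Lemma 7.3 (One-sided soft maximum).** The function $H_1$ is convex and $C^1$, with
$$\|\nabla H_1\|_1\le1,\qquad \|\nabla H_1(y)-\nabla H_1(y')\|_1\le4\|y-y'\|_\infty.$$
For every $t$,
$$\max_{s\ge t}(y_s-2s)\le H_t(y)\le\max_{s\ge t}y_s-2t+1.$$
If $y_t\ge y_s$ for all $s>t$, then $H_t$ coincides with $y_t-2t+1$ near $y$.

The smoothness constant does not depend on $M$. This is what removes the logarithm from [GN15].

## 8 Discussion

For Lipschitz objectives, the minimax $\ell_p/\ell_q$ error is now known up to universal constants when $T\le d$, and up to the constant in the exponent when $T>d$. Randomization does not improve it, and polynomial time suffices to attain it. Our constants and polynomials are large, and we have not tried to make the method practical.

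For smooth objectives, our lower bound is restricted to deterministic algorithms and $T\le cd$. We leave the sharp randomized and low-dimensional smooth rates for general $p,q$ open. We also do not settle whether the fat-shattering dimension determines the complexity for general pairs of convex bodies, a question discussed in [BGMM26].

## Appendix A Proofs from Section 3

*Proof of Proposition 3.2.* Let $x^\star$ minimize $f$ over $\mathcal X$.

For part 1, query $z_t$ and reply with the subgradient divided by $G$. Since $x^\star$ does not survive, some round has $f(z_t)-f^\star\le G\langle g_t,z_t-x^\star\rangle<G\gamma$. Return the best query.

For part 2, let $l_w$ be the tangent of $f$ at $w$, so that $l_w\le f\le l_w+L\|\cdot-w\|_q^\nu$. We maintain $y\in\mathcal X$ and $U\ge f(y)$. Initially $y$ minimizes $l_0$ over $\mathcal X$, and $U=l_0(y)+L(R\,\mathcal E(1))^\nu$. Then $U-f^\star\le L(R\,\mathcal E(1))^\nu$.

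**A phase.** For $N=1,2,4,\dots$, start a new game of length $N$, and put
$$\gamma=\gamma_N,\qquad\alpha=1/N,\qquad\varepsilon=\varepsilon_N=2L\alpha^{\nu-1}\gamma^\nu.$$
Given the current proposal $z$, query $w=(1-\alpha)y+\alpha z$. Define
$$\vartheta(a)=\min_{x\in\mathcal X}\{l_w(x)+\langle a,z-x\rangle\}-\gamma\|a\|_{q^*}.$$
By duality, $\max_a\vartheta(a)$ is the minimum of $l_w$ over $\mathcal X\cap(z+\gamma B_q^d)$. Compute a point $z'$ of this set and a vector $a$ with $l_w(z')\le\vartheta(a)+\varepsilon$.

*Descent step.* If $l_w(z')\le U-\varepsilon$, set $y'=(1-\alpha)y+\alpha z'$. Then
$$f(y')\le(1-\alpha)U+\alpha(U-\varepsilon)+L(\alpha\gamma)^\nu=U-\alpha\varepsilon/2.$$
Replace $(y,U)$ by $(y',U-\alpha\varepsilon/2)$ and keep the same proposal.

*Cut step.* Otherwise $\vartheta(a)>U-2\varepsilon$. If $U-f^\star\ge2\varepsilon$, this implies $\vartheta(a)>l_w(x^\star)$, and hence
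$$\langle a,z-x^\star\rangle>\gamma\|a\|_{q^*}.$$
End the phase if $a=0$. If $a\ne0$, reply with $a/\|a\|_{q^*}$, and end the phase when the strategy stops.

**Number of queries.** Since $x^\star$ does not survive and $U$ never increases, the phase ends with $U-f^\star<2\varepsilon_N$. It starts with $U-f^\star\lesssim\varepsilon_N$, by the initialization or because $\varepsilon_{N/2}\asymp\varepsilon_N$. Since $U\ge f^\star$, it has $O(N)$ descent steps, and it has at most $N$ cut steps.

A budget of $T$ queries therefore completes a phase with $N\asymp T$, unless $T=O(1)$, when the initial point suffices. This proves the error bound.

**Running time.** The set $\mathcal X\cap(z+\gamma B_q^d)$ contains a ball of radius $R/\operatorname{poly}(d)$. A maximizer of $\vartheta$ has $\ell_{q^*}$-norm at most $2R\,\mathcal E(1)\|\nabla f(w)\|_{q^*}/\gamma$, and $\vartheta$ has a closed form. Finally, $\|\nabla f(w)\|_{q^*}\le\|\nabla f(0)\|_{q^*}+L(R\,\mathcal E(1))^{\nu-1}$. The ellipsoid method thus finds $z'$ and $a$ within the time stated in Theorem 2.2. ∎

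## Appendix B Proofs from Section 5

*Proof of Lemma 5.2.* Let $x$ survive. Take $m=\tilde x$, $V_S=\sigma I$, and all other rows zero. By Hölder's inequality and $\sigma\le1/4$,
$$\|V^\top a_j\|\le\sigma\sqrt2\,(2N)^{1/r-1/2}\le\gamma/2.$$
So $\omega(V,a_j)<2\gamma$ and the point is feasible. Halving $V$ makes it strictly feasible. Using $\tilde x_i\le\tilde x_i^p+1$, its value is at most
$$2\lambda\sum_{i\in S}\tilde x_i+\lambda\sum_{i\notin S}\tilde x_i^p\le2\lambda(N+k).\qquad∎$$

### B.1 Optimality conditions

Let $(m,V)$ minimize a strictly feasible $P(S,t)$, and let $(m',V')$ be feasible. After rotating $V'$, we can write
$$V'=VQ+F,\qquad Q=Q^\top\succ0,\qquad F_S=0.$$
The program is convex in $(m',Q,F)$. Put $\Delta m=m'-m$ and $\Delta V=V'-V$.

Index the cuts and the orthant constraints together by $j$. For an orthant constraint, $a_j$ is a negative coordinate vector supported in $S$, and $\omega_j=\|V^\top a_j\|>0$. For a cut, $\omega_j=\omega(V,a_j)\ge\gamma$. With Lagrange multipliers $\mu_j\ge0$, set $w_j=\mu_j\omega_j$ and $u_j=V^\top a_j/\omega_j$. Then $\|u_j\|\le1$. Define
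$$\beta_j=\langle u_j,(Q-I)u_j\rangle+\frac{\langle a_j,Fu_j\rangle}{\omega_j},\qquad e_j=-\frac{\langle a_j,\Delta m\rangle}{\omega_j}-\beta_j.$$
The linearization of constraint $j$ in the direction $(\Delta m,\Delta V)$ is $-\omega_je_j$. Hence $e_j\ge0$ whenever $w_j>0$.

Let $Y_i=(m_i,V_i)$, and let $\mathcal D_i$ be the Bregman divergence of $\psi$ at $Y_i'$ from $Y_i$. First-order optimality of the Lagrangian gives
$$\Phi_S(m',V')-\Phi^\star(S,t)\ge\big[\operatorname{tr}(Q-I)-\log\det Q\big]+\sum_{i\notin S}\mathcal D_i+\sum_jw_je_j.\tag{4}$$
Every term on the right is nonnegative.

Write $\mathcal D_h$ for the Bregman divergence of $h$. The second summand of $\psi$ gives
$$\mathcal D_i\ge\kappa\,\mathcal D_h(\rho_i',\rho_i)+\kappa\,h'(\rho_i)\Big(\rho_i'-\frac{\langle Y_i,Y_i'\rangle}{\rho_i}\Big).\tag{5}$$
The last term is nonnegative, and it is read as zero if $\rho_i=0$.

Let $b\le4\tau$, and suppose that one of $\rho_i,\rho_i'$ is at most $b/2$ and the other is at least $b$. Since $h''\ge\kappa b^{r-2}$ on $(b/2,b)$,
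$$\mathcal D_i\ge\kappa^2b^r/8.\tag{6}$$
For $b\ge\tau$ this exceeds $1$, so by (4) it cannot occur at a $1$-optimal point.

### B.2 Proof of Lemma 5.3

By (6) with $b=\tau$, the minimizer has $\rho_i>\tau/2$.

Let $(m',V^+)$ be feasible for $P(S\cup\{i\},t)$. Rotate $V^+$ so that its $i$-th row is $(0,\dots,0,v)$, where $0<v\le m_i'+\sigma$. Delete the last column to obtain $V'$. No width or row length increases, so $(m',V')$ is feasible for $P(S,t)$. Moreover, $V_i'=0$ and $|\det V^+_{S\cup\{i\}}|=v\,|\det V_S'|$.

Let $\chi=m_i'/\sigma>-1$. Since $\chi-\log(1+\chi)\ge(|\chi|-1)/2$,
$$\Phi_{S\cup\{i\}}(m',V^+)\ge\Phi_S(m',V')-\psi(m_i',0)+\lambda|m_i'|-\tfrac12.$$
Apply (4) and keep only $\mathcal D_i$. The $i$-th row of $V'$ stays zero under rotation, and $|\partial_y\psi|\le\lambda$. The right side is therefore at least
$$\Phi^\star(S,t)+\langle\nabla\psi(Y_i),Y_i\rangle-\psi(Y_i)-\tfrac12.$$
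The function $xh'(x)-h(x)$ is nondecreasing and equals $\kappa x^r$ on $[0,4\tau]$. Thus
$$\langle\nabla\psi(Y_i),Y_i\rangle-\psi(Y_i)\ge\kappa^2(\tau/2)^r\ge\frac{\kappa^2\tau\lambda}{64}=8\lambda\kappa^{-2}.$$
Since $\lambda\kappa^{-2}\ge1/2$, the lemma follows. ∎

### B.3 Proof of Lemma 5.4

Two applications of (6) give $\rho_i<2\tau$ and then $\rho_i'<4\tau$ for all $i\notin S$. Thus $h(x)=x^r$ on all arguments below. By (4),
$$\|Q-I\|_F\lesssim\sqrt\delta,\qquad\sum_{i\notin S}\mathcal D_i\le\delta,\qquad\sum_jw_je_j\le\delta.$$
The assumption $N\ge\kappa^{-3}$ gives $\gamma\ge\kappa^{1-3/r}$. Hence
$$\kappa^{1/r-1}\le e^{1/e},\qquad\kappa^{-2/r}\lesssim\gamma.\tag{7}$$

**Stationarity.** Let $D$ be diagonal, with $D_i=r\kappa\rho_i^{r-2}$ if $i\notin S$ and $\rho_i>0$, and $D_i=0$ otherwise. The gradient of the penalty with respect to $V$ is $DV$. Put
$$W=\sum_j\frac{w_j}{\omega_j}\,a_ju_j^\top+DV.$$
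Stationarity in $Q$ and in $F$ gives, respectively,
$$V^\top W=\sum_jw_ju_ju_j^\top+V^\top DV=I,\qquad W_i=0\quad(i\notin S).\tag{8}$$
In particular, $W_S^\top=V_S^{-1}$, $\|D^{1/2}V\|\le1$, and $\sum_iD_i\|V_i\|^2\le k$. Since $\rho_i^r\le|m_i|^r+D_i\|V_i\|^2/\kappa$,
$$\sum_{i\notin S}\rho_i^r\le\Phi^\star(S,t)+k/\kappa\lesssim N.$$

Let $x$ be supported on $\{i:D_i>0\}$, and let $0\le y_i\le1$. Hölder's inequality with exponents $2$ and $2r/(2-r)\ge2$ gives
$$\|(x_iy_i)_i\|_r\le\Big(\kappa^{-1}\sum_iD_ix_i^2\Big)^{1/2}\Big(\sum_{i\notin S}y_i^2\rho_i^r\Big)^{1/r-1/2},\tag{9}$$
where the last factor is $1$ if $r=2$. Taking all $y_i=1$ yields
$$\|x\|_r\lesssim\gamma\,\|D^{1/2}x\|.\tag{10}$$

**Inactive centers.** For $i\notin S$ with $\Delta m_i\ne0$, the first summand of $\psi$ gives
$$\mathcal D_i\ge\frac{r\kappa}2\,(\Delta m_i)^2\,(\rho_i+|\Delta m_i|)^{r-2}.$$
If $|\Delta m_i|<\rho_i$, this is at least $D_i(\Delta m_i)^2/4$. Otherwise it is at least $r\kappa|\Delta m_i|^r/4$, and in that case $D_i\|V_i\|\,|\Delta m_i|\le r\kappa|\Delta m_i|^r$.

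Use (10) and $\|D^{1/2}V\|\le1$ for the first group of rows, and sum directly over the second. With (7), we obtain
$$\|\Delta m_{S^c}\|_r\lesssim\gamma\sqrt\delta+(\delta/\kappa)^{1/r}\lesssim\gamma\sqrt\delta,\qquad\|V^\top D\,\Delta m\|\le2\sqrt\delta+4\delta.\tag{11}$$

**Inactive shapes.** First consider rows with $\rho_i'\ge2\rho_i$. Here $\|\Delta V_i\|\le2\rho_i'$, and $\mathcal D_i\ge\kappa^2(\rho_i')^r/8$ by (6). These rows contribute $O((\delta/\kappa^2)^{1/r})=O(\gamma\sqrt\delta)$ to $\|\Delta V_{S^c}\|_{r,2}$.

For rows with $\rho_i'<2\rho_i$, put $E_i=Y_i'-(\rho_i'/\rho_i)Y_i$ and $y_i=\|V_i\|/\rho_i$. We have $\|E_i\|^2=2\rho_i'(\rho_i'-\langle Y_i,Y_i'\rangle/\rho_i)$. So (5) gives
$$\mathcal D_i\ge\tfrac14D_i\big(\kappa(\rho_i'-\rho_i)^2+\|E_i\|^2\big),$$
while
$$\|\Delta V_i\|\le\|E_i\|+|\rho_i'-\rho_i|\,y_i.$$
By (10), the terms $\|E_i\|$ contribute $O(\gamma\sqrt\delta)$. For the other terms, note that $\sum_iy_i^2\rho_i^r\le k/\kappa\le\kappa N$. By (9) and (7), they contribute at most
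$$(4\delta/\kappa^2)^{1/2}(\kappa N)^{1/r-1/2}=2\sqrt\delta\,\kappa^{1/r-1}\gamma\lesssim\gamma\sqrt\delta.$$
Finally, (10) gives
$$\|V_{S^c}(Q-I)\|_{r,2}\lesssim\gamma\|D^{1/2}V(Q-I)\|_F\lesssim\gamma\sqrt\delta.$$
Since $F=\Delta V-V(Q-I)$, we conclude that
$$\|F\|_{r,2}\lesssim\gamma\sqrt\delta.\tag{12}$$

**Active centers.** Let $\xi=V_S^{-1}\Delta m_S$. By (8),
$$\xi=W^\top\Delta m=-\sum_jw_j(e_j+\beta_j)u_j+V^\top D\,\Delta m.$$
Using $\sum_jw_ju_ju_j^\top\preceq I$ and (11),
$$\|\xi\|\lesssim\sqrt\delta+\Big(\sum_jw_j\beta_j^2\Big)^{1/2}.$$
The first part of $\beta_j$ satisfies $\sum_jw_j\langle u_j,(Q-I)u_j\rangle^2\le\|Q-I\|_F^2$.

The second part vanishes for orthant constraints, because $F_S=0$. For cuts, its absolute value is at most $\sqrt2\|Fu_j\|_r/\gamma$. Minkowski's inequality in $L^{2/r}(w)$ gives
$$\sum_jw_j\|Fu_j\|_r^2\le\Big(\sum_i\Big(\sum_jw_j\langle F_i,u_j\rangle^2\Big)^{r/2}\Big)^{2/r}\le\|F\|_{r,2}^2.$$
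By (12), it follows that $\|\xi\|\lesssim\sqrt\delta$.

**Conclusion.** The vector $\Delta m-V\xi$ vanishes on $S$. By (10) and (11), its $\ell_r$-norm is $O(\gamma\sqrt\delta)$. For $\|a\|_{r^*}\le\sqrt2$, therefore,
$$|\langle a,\Delta m\rangle|\lesssim\sqrt\delta\,(\|V^\top a\|+\gamma).$$
Likewise,
$$\|\Delta V^\top a\|\le\|Q-I\|\,\|V^\top a\|+\sqrt2\|F\|_{r,2}\lesssim\sqrt\delta\,(\|V^\top a\|+\gamma).$$
These two bounds imply (2). ∎

## Appendix C Proofs from Section 7

*Proof of Lemma 7.1.* Suppose that a matrix works in dimension $D\le d$ with a cube of radius $\alpha$. Padding with zero columns preserves $\alpha$. Replacing each column by $b=\lfloor d/D\rfloor$ copies, scaled by $b^{-1/q^*}$, gives radius $\alpha b^{1/q-1/p}$. In dimension $d$ we can therefore achieve
$$\tfrac12\,\alpha\,(d/D)^{(1/q-1/p)_+}.\tag{13}$$
If $q\ge2$ or $M=1$, the identity matrix with $D=M$ and $\alpha=M^{-1/p}$ proves the lemma.

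Otherwise, set
$$k=\big\lfloor\min\{p^*,q^*,\log_{C_0}(d/M),M\}\big\rfloor,\qquad D=C_0^kM\le d.$$
Then $k\ge1$ and $k\gtrsim\Lambda(M)$.

Fix $v\in\mathbb R^M$, and let $\epsilon$ be a uniform sign vector. Split $[M]$ into $k$ blocks of size at most $2M/k$. By Paley–Zygmund and symmetry, each block $J$ satisfies $\langle\epsilon_J,v_J\rangle\ge\|v_J\|_2/2$ with probability at least $3/32$. The blocks are independent, so
$$\Pr\Big[\langle\epsilon,v\rangle\ge\sqrt{k/(8M)}\,\|v\|_1\Big]\ge11^{-k}.$$

Let $\Sigma$ have $D$ independent columns distributed as $\epsilon$. By the uniform law of large numbers for VC classes [Ver18, Section 8.3], some realization approximates the probabilities of all halfspaces within $C\sqrt{M/D}=C\,C_0^{-k/2}$. For large $C_0$, this error is at most $11^{-k}/2$, and $D\,11^{-k}/2\ge M$.

Thus, for every $v$, at least $M$ columns have inner product at least $\sqrt{k/(8M)}\|v\|_1$ with $v$. Comparing support functions,
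$$\Sigma\big(B_\infty^D\cap MB_1^D\big)\supseteq\sqrt{kM/8}\;B_\infty^M.$$
Also $B_\infty^D\cap MB_1^D\subseteq M^{1/p}B_p^D$. Hence $D^{-1/q^*}\Sigma$ works with $\alpha=\sqrt{k/8}\,M^{-\theta}C_0^{-k/q^*}$. In (13), the total power of $C_0$ is $-k/\min\{p^*,q^*\}\ge-1$. The resulting radius is at least $c\,\mathcal E(M)$. ∎

*Proof of Lemma 7.3.* The map $(a,b)\mapsto b+\varphi(a-b)$ is convex, $C^1$, and nondecreasing in both arguments. It is at least $\max\{a,b\}$, and it equals $a+1$ when $a\ge b$. Convexity and the two bounds on $H_t$ follow by backward induction.

If $t<M$ and $y_t\ge y_s$ for all $s>t$, then $H_{t+1}(y)\le y_t-2t-1$. This proves the locality claim, which is trivial for $t=M$.

Now differentiate along a line with direction $v$, where $\|v\|_\infty\le1$. We have
$$H_t'=(1-\varphi')H_{t+1}'+\varphi'v_t,$$
so $|H_t'|\le1$. Since $\varphi''\le\varphi'\le1$, almost everywhere on the line
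$$H_t''\le(1-\varphi')H_{t+1}''+\varphi'\,(v_t-H_{t+1}')^2.$$
Starting from $H_M''=0$, induction gives $H_t''\le4$. For a convex function on $\mathbb R^M$, this bound along all such lines is equivalent to the stated Lipschitz bound on the gradient. ∎

## Appendix D Proofs of the final results

*Proof of Theorem 3.1.* Let $R=1$. Proposing $0$ wins in one round at depth $2\mathcal E(1)$, which handles $N=O(1)$. It therefore suffices to win in $O(N)$ rounds and then divide $N$ by a constant.

**The case $N\ge d$.** Temporarily rescale to $R=d^{1/p}$. Apply Proposition 4.2 with $K=d$, $\Gamma=d^{(1/q-1/2)_+}$ and $\eta=e^{-N/d}$. It wins at depth $2Rd^{-\theta}e^{-N/d}$ in $O(N)$ rounds.

**The case $N\le d$, $p\ge2$.** Use Fact 5.5 with $s=\max\{2,\min\{p,q\}\}$. The domain has $\ell_s$-radius $d^{1/s-1/p}$, and replies have $\ell_{s^*}$-norm at most $d^{(1/q-1/s)_+}$. The depth is $O(d^{(1/q-1/p)_+}N^{-1/s})=O(\mathcal E(N))$. If $s=\infty$, propose $0$.

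**The case $N\le d$, $p<2$.** Define $r\in[p,2]$ by
$$r^*=\max\big\{2,\min\{p^*,q^*,\log(ed/N)\}\big\}.$$
Against replies in $B_{r^*}^d$, we can win at depth $C\sqrt{r^*}N^{1/r-1/p-1/2}$. For $N\ge\kappa^{-3}$ this is Theorem 5.1. For smaller $N$ it is Fact 5.5 with $s=r$, because $N^{1/p-1/r}\le\kappa^{-3\kappa}\lesssim1$. If $q\ge2$, then $r=2$ and we are done.

If $q<2$, replies have $\ell_{r^*}$-norm at most $d^{1/q-1/r}$. The depth becomes
$$C\sqrt{r^*}\,(d/N)^{1/q-1/r}N^{-\theta}.$$
Either $r=\max\{p,q\}$ or $r^*\ge\log(ed/N)$. In both cases $(d/N)^{1/q-1/r}\le e\,(d/N)^{(1/q-1/p)_+}$. This suffices when $r^*\le2\Lambda(N)$.

Otherwise $\Lambda(N)=N\le q^*$, and
$$\mathcal E(N)=\mathcal E(1)N^{-(1/p-1/q)_+}\ge\mathcal E(1)N^{-1/N}\gtrsim\mathcal E(1).$$
Proposing $0$ then suffices. Section 6 gives the running time in all cases. ∎

*Proof of Theorem 2.1.* Part 1 follows from Theorem 3.1 and Proposition 3.2.

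For part 2, take $A$ from Lemma 7.1 with $M=\max\{1,\lfloor\bar T/C_0\rfloor\}$ and cube radius $\alpha\gtrsim\mathcal E(\bar T)$. Let $F$ be convex and $1$-Lipschitz in $\ell_\infty$ on $[-1,1]^M$. At the cost of one query, normalize $F(0)=0$. Extend $F$ to $\mathbb R^M$ by
$$\widetilde F(y)=s\,F(y/s)+2(s-1),\qquad s=\max\{1,\|y\|_\infty\}.$$

As a function of independent variables $(y,s)$ with $s\ge\max\{1,\|y\|_\infty\}$, this expression is jointly convex. It is $1$-Lipschitz in $y$, and its slopes in $s$ lie in $[0,2]$. So $\widetilde F$ is convex and $3$-Lipschitz. It agrees with $F$ on the cube, and $\widetilde F(y)\ge F(y/s)$ everywhere.

Define
$$f(x)=\frac{G\alpha R}3\,\widetilde F\Big(\frac{Ax}{\alpha R}\Big).$$
This function is $G$-Lipschitz in $\ell_q$, and $f^\star=(G\alpha R/3)\min F$. Its germ at $x$ is determined by the germ of $F$ at the corresponding point $y/s$.

An algorithm for $f$ thus yields an algorithm for $F$ with $T+1$ local queries, whose error is at most $3/(G\alpha R)$ times the error for $f$. Fact 7.2 and $(T+1)/M\lesssim1+T/d$ complete the proof. ∎

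*Proof of Theorem 2.2.* Part 1 follows from Theorem 3.1 and Proposition 3.2.

For part 2, let $M=T+1\le d/C_0$, and treat the output as query number $M$. Take $A$ and $\alpha\gtrsim\mathcal E(T)$ from Lemma 7.1, and put $\beta=\alpha R/(4M)$.

At query $x_t$, choose an unused row $i_t$ maximizing $|(Ax_t)_i|$. Choose a sign $\epsilon_t$ with $\epsilon_t(Ax_t)_{i_t}\ge0$. Define
$$y_t(x)=\epsilon_t(Ax)_{i_t}/\beta,\qquad f(x)=\tfrac L4\,\beta^\nu H_1(y(x)).$$
Whatever the later choices, $y_t(x_t)\ge y_s(x_t)$ for $s>t$. By Lemma 7.3, the germ of $f$ at $x_t$ depends only on the first $t$ choices. The oracle can therefore answer consistently with the final function.

We have $\|y(x)-y(x')\|_\infty\le\|x-x'\|_q/\beta$, and $\min\{2,4u\}\le4u^{\nu-1}$ for $u\ge0$. Lemma 7.3 then shows that $f$ has Hölder constant at most $L$.

At the output, $H_1\ge y_M(x_M)-2M\ge-2M$. Some $x\in\mathcal X$ has $y_t(x)=-4M$ for all $t$, and there $H_1\le-4M$. The error is at least
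$$\frac L2\,M\beta^\nu\ge\frac L{32}(\alpha R)^\nu M^{1-\nu}\gtrsim LR^\nu\,\mathcal E(T)^\nu\,T^{1-\nu}.\qquad∎$$
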